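\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Optimal regularity]{The optimal regularity exponent for the singular $p$-Laplacian near uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal interior regularity of $p$-harmonic mappings and of $p$-harmonic functions in every dimension $n$, for $p<2$ close to $2$. Mappings into any Euclidean space are of class $C^{2,\kappa-2}$, where $\kappa$ is the positive root of $(p-1)\kappa^2+(n-p)\kappa=2n$, and this exponent is attained. For functions the optimal exponent is larger. It is the degree of a homogeneous solution invariant under $O(\lfloor n/2\rfloor)\times O(\lceil n/2\rceil)$, and for $n\geq3$ it is smaller than the planar exponent. Both results include the endpoint and hold as Schauder estimates for the $p$-Poisson equation.
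\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The subject of this paper is the exact degree of smoothness of solutions of
\begin{equation}\label{EQ}
-\dv(|Du|^{p-2}Du)=f\quad\text{in }B_1\subset\R^n,
\end{equation}
where $n\geq2$, $1<p<2$, $u$ takes values in $\R^N$, and $f$ is bounded. A solution is a map $u\in W^{1,p}(B_1;\R^N)$ satisfying \eqref{EQ} in the sense of distributions. It is called $p$-harmonic when $f=0$.

For every $p>1$, $p$-harmonic functions and mappings have H\"older continuous gradients \cite{Ur,Uh,Di,T,AF}, and they are smooth where the gradient does not vanish. The question is therefore how slowly a solution can flatten at a critical point. For $n=2$ and $N=1$ it was answered by Iwaniec and Manfredi \cite{IM}; see \cite{MSTU} for uniform estimates. Mercuri, Riey and Sciunzi \cite{MRS} studied the Dirichlet problem in any dimension for $p$ near $2$. For given $q<\infty$ and $\alpha<1$, they obtained $W^{2,q}$ and $C^{1,\alpha}$ regularity in an interval of values of $p$ which shrinks to the point $2$ as $q\to\infty$ or $\alpha\to1$. They pointed to the optimal regularity of $p$-harmonic mappings for $n>2$ as the open problem in the background. Related estimates for systems are in \cite{BC}.

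There has been much recent progress for $p>2$ and $N=1$. S.-C.~Lee and T.~Lee \cite{LL} found the first order behaviour of the optimal exponent as $p\downarrow2$, and T.~Lee and Oh \cite{LO} proved the $C^{p'}$ conjecture. Oh \cite{Oh} showed that, for $p$ slightly above $2$, the planar exponent is optimal in every dimension. For $p<2$, Behn, Diening and Nowak \cite{BDN} conjectured that all $p$-harmonic mappings are $C^2$. They proved this for planar systems with $p\geq7/6$, and for functions when $n=3$, $p\geq4/3$ or $n=4$, $p\geq200/101$. Upper bounds for the regularity come from the examples of Balci, Behn, Diening and Storn \cite{BBDS} and of Kauranen and Siltakoski \cite{KS}. These show that the planar exponent cannot be the answer for $p$ slightly below $2$. To our knowledge the optimal exponent was not known for any $n\geq3$ and $p<2$.

We find it, for functions and for mappings, when
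\[
\e:=2-p>0
\]
is small. As in \cite{MRS}, we start from the nondivergence form
\begin{equation}\label{formal}
\Delta u=\e\,Du\,D\log|Du|-|Du|^{\e}f .
\end{equation}
Near a critical point of lowest order, $u$ is close at each scale to an element of the space $\mathcal H$ of harmonic homogeneous quadratic polynomials $y:\R^n\to\R^N$. The first term on the right of \eqref{formal} makes this polynomial drift slowly from scale to scale, and the drift decides the exponent. The next inequality says that the decay is slowest when $|Dy|$ is radial. Here $\nabla$ is the gradient on the unit sphere $\Sp$.

\begin{proposition}\label{key}
Every $y\in\mathcal H\setminus\{0\}$ satisfies
\[
(n+4)\int_{\Sp}\nabla|y|^2\cdot\nabla\log|Dy|\ \geq\ 8\int_{\Sp}|y|^2\,\big|\nabla\log|Dy|\big|^2 .
\]
\end{proposition}

Let $\kappa=\kappa(n,p)$ be the positive root of
\begin{equation}\label{kappa}
(p-1)\kappa^2+(n-p)\kappa=2n,\qquad\text{so that}\quad \kappa=2+\frac{2\e}{n+2}+O(\e^2).
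\end{equation}

\begin{theorem}\label{thm1}
For every $n\geq2$ there is $\delta=\delta(n)>0$ such that the following holds for $2-\delta<p<2$ and all $N\geq1$, with $k=\kappa$. Let $u$ solve \eqref{EQ}.
\begin{itemize}
\item[(i)] If $f$ is bounded, then $u\in W^{2,q}(B_{1/2})$ for every $q<\infty$, and $u(x)-u(x_0)=O(|x-x_0|^k)$ at every critical point $x_0$.
\item[(ii)] If $f\in C^{0,\beta}(\overline B_1)$ with $0<\beta\leq k-2$, then
\[
\|u\|_{C^{2,\beta}(B_{1/2})}\leq CM,\qquad |D^2u|\leq CM^{\frac1{k-1}}|Du|^{\frac{k-2}{k-1}}\quad\text{in }B_{1/2},
\]
where $M=\|u\|_{L^1(B_1)}+\|f\|_{C^{0,\beta}(B_1)}^{1/(p-1)}$ and $C=C(n,N,p,\beta)$.
\item[(iii)] The $p$-harmonic mappings on $\R^n$ which are homogeneous of degree $\kappa$ are exactly the maps $|x|^{\kappa-2}y(x)$ with $y\in\mathcal H$ and $|y|$ constant on $\Sp$.
\end{itemize}
\end{theorem}

Examples of the type in (iii) were given in \cite{BBDS}. One of them is
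\[
u(x)=|x|^{\kappa-2}\Big(x\otimes x-\frac{|x|^2}{n}I\Big),
\]
which is not $C^{2,\beta}$ for any $\beta>\kappa-2$. Thus the range of $\beta$ in (ii) is optimal, even for $f=0$, as soon as $N\geq(n-1)(n+2)/2$. Applying (ii) to $R^{-k}u(R\,\cdot)$ and letting $R\to\infty$ gives the matching Liouville theorem: an entire $p$-harmonic mapping which is $o(|x|^k)$ at infinity is affine. Note also that in (i) one interval of values of $p$ serves all $q$.

A nonzero scalar $y\in\mathcal H$ cannot have constant modulus on $\Sp$, and functions turn out to be smoother. Put $j=\lfloor n/2\rfloor$ and $l=\lceil n/2\rceil$, and write $x=(x',x'')\in\R^j\times\R^l$. Let $P_*$ be the positive multiple of $l|x'|^2-j|x''|^2$ whose Hessian $H_*$ has norm one. By Lemma \ref{exist} below, $P_*$ continues for small $\e$ to an $O(j)\times O(l)$-invariant homogeneous $p$-harmonic function $U$. Its degree $\sigma=\sigma(n,p)$ satisfies
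\begin{equation}\label{sigma}
\sigma=2+\mu_*\e+O(\e^2),\qquad \mu_*=\mu_{j,l}:=\int_0^\infty\frac{(1+\tau l/j)^{-j/2}(1+\tau j/l)^{-l/2}}{(1+\tau)^2}\,d\tau .
\end{equation}
One finds $\mu_*=\frac2{n+2}$ for even $n$, and $\mu_*=\frac{4\pi}{3\sqrt3}-2$ for $n=3$.

\begin{theorem}\label{thm2}
For every $n\geq2$ there is $\delta=\delta(n)>0$ such that, for $2-\delta<p<2$ and $N=1$, statements (i) and (ii) of Theorem \ref{thm1} hold with $k=\sigma$. Moreover, if $f$ is bounded and $Du(x_0)=0$, there are $a\in\R$ and $R\in O(n)$ such that
\[
r^{-\sigma}\big(u(x_0+rx)-u(x_0)\big)\longrightarrow a\,U(Rx)\quad\text{in }C^1(\overline B_1)\text{ as }r\to0 .
\]
\end{theorem}

The function $U$ shows that $\sigma$ is optimal, and parts (i) and (iii) of Theorem \ref{thm1} give $\sigma>\kappa$. The singularity of $U$ also persists under small perturbations (Proposition \ref{stable}).

Two ideas in the proofs come from elsewhere. That the quadratic part of a solution governs the exponent near $p=2$ is exploited, for $p>2$, in \cite{LO}; see also \cite{LL,Oh}. Following the projection of a solution onto $\mathcal H$ across scales is a technique used by Andersson, Shahgholian and Weiss \cite{ASW} for a free boundary problem. An expansion in $\e$ gives the exponent only up to an error, and the main work here is to remove that error. For mappings this is delicate, because many $y$ with radial $|Dy|$ do not have radial modulus, and these are separated from the true extremals only at order $\e^2$. We use a Lyapunov functional which sees both orders at once.

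\subsection{Related questions}
Our results are perturbative, and they leave the following problems open.
\begin{itemize}
\item[A)] We do not compute $\delta(n)$. Are $\kappa$ and $\sigma$ optimal for all $1<p<2$? The examples in Theorem \ref{thm1}(iii) exist in that whole range.
\item[B)] What is the optimal exponent when $N\geq2$ is too small for such examples to exist?
\item[C)] What is the optimal exponent for mappings when $p$ is slightly above $2$?
\item[D)] Do the same exponents hold up to the boundary in the Dirichlet problem of \cite{MRS}?
\end{itemize}

\subsection{Organization of the paper}
Section \ref{prel} reduces both regularity statements to a growth estimate and proves Proposition \ref{key}. Theorem \ref{thm1} is proved in Section \ref{pf1}. Section \ref{scalar} studies the drift of the quadratic part for $N=1$ and the stability of $U$. Theorem \ref{thm2} is proved in Section \ref{pf2}.

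\subsection{Notation}
\begin{itemize}
\item Norms of vectors, matrices and tensors are Euclidean.
\item $\av{F}$ is the mean of $F$ over $\Sp$, and $\|F\|^2=\av{|F|^2}$.
\item $[F]_r=\big(|B_r|^{-1}\int_{B_r}|F|^{2n}\big)^{1/2n}$.
\item $\E$ is the expectation for a standard Gaussian vector $x\in\R^n$. On functions homogeneous of degree zero it agrees with $\av{\,\cdot\,}$.
\item $c,C$ are positive constants which depend only on $n$ unless we say otherwise. The number $\e$ is always small in terms of $n$.
\end{itemize}

\section{Preliminaries}\label{prel}

We use the Calder\'on--Zygmund estimates for the Laplacian \cite[Chapter 9]{GT}. They hold for $\R^N$-valued maps with constants independent of $N$, by the Marcinkiewicz--Zygmund extension theorem. For $h\in W^{2,2n}(B_r)$ we also have
\begin{equation}\label{morrey}
\sup_{B_r}|Dh-Dh(0)|\leq Cr[D^2h]_r,\qquad \Big[\frac{Dh-Dh(0)}{|x|}\Big]_r\leq2[D^2h]_r .
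\end{equation}
The first bound is Morrey's inequality. The second follows from $Dh(x)-Dh(0)=\int_0^1D^2h(sx)x\,ds$ and Minkowski's inequality.

\subsection{The equation in nondivergence form}
For $X=(X^a_i)$ and $Z=(Z^a_{im})$, let $X\cdot Z\in\R^n$ have components $\sum_{a,m}X^a_mZ^a_{im}$. Set
\[
\cN(X)[Z]=\frac{X\,(X\cdot Z)}{|X|^2}\in\R^N,\qquad \cN(0)=0 .
\]
Then
\begin{equation}\label{Nlip}
|\cN(X)[Z]|\leq|Z|,\qquad|\cN(X)[Z]-\cN(X')[Z]|\leq C|Z|\min\Big\{1,\frac{|X-X'|}{|X'|}\Big\}.
\end{equation}
The next lemma is a local version of the argument of \cite{BC,MRS}.

\begin{lemma}\label{nondiv}
Let $u$ solve \eqref{EQ} with $|f|\leq1$. Then $u\in W^{2,2n}_{\rm loc}(B_1)$,
\[
\|u\|_{W^{2,2n}(B_{3/4})}\leq C(n,N)\big(1+\|u\|_{L^1(B_1)}\big),
\]
and
\begin{equation}\label{ND}
\Delta u=\e\,\cN(Du)[D^2u]-|Du|^\e f\quad\text{a.e. in }B_1.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\iota<1$ choose $\varphi_\iota\in C^\infty(\overline B_1)$ with $\varphi_\iota\to u$ in $W^{1,p}$ as $\iota\to0$. Given $w\in C^1(\overline B_1)$, consider the linear problem
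\[
\Delta v=\e\,\frac{Dw\,(Dw\cdot D^2v)}{\iota+|Dw|^2}-(\iota+|Dw|^2)^{\e/2}f,\qquad v=\varphi_\iota\ \text{on }\partial B_1 .
\]
For small $\e$ the contraction principle gives a unique solution in $W^{2,2n}(B_1)$, of norm at most $C(\varphi_\iota)(1+\|w\|_{C^1}^\e)$. The map $w\mapsto v$ is continuous and compact on $C^1(\overline B_1)$, and it preserves a large ball. So it has a fixed point $u_\iota$.

This map solves the Euler--Lagrange system of the convex functional $\int\frac1p(\iota+|Dv|^2)^{p/2}-f\cdot v$, and is therefore a minimizer. Comparison with $\varphi_\iota$, lower semicontinuity and strict convexity give $u_\iota\rightharpoonup u$ in $W^{1,p}$. Since $|\Delta u_\iota|\leq\e|D^2u_\iota|+|Du_\iota|+2$, the interior Calder\'on--Zygmund estimate, interpolation and absorption give the stated bound for $u_\iota$, and a similar one on every $B_r$ with $r<1$. Hence $u_\iota\to u$ in $C^1_{\rm loc}$ and weakly in $W^{2,2n}_{\rm loc}$. This yields \eqref{ND} on the open set $\{Du\neq0\}$. On $\{Du=0\}$ both sides vanish almost everywhere.
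\end{proof}

\subsection{The mean Hessian}
For $h\in W^{2,2n}(B_1)$, let $H_h(r)$ be the trace-free part of the mean of $D^2h$ over $B_r$, taken componentwise. Put
\[
e_h(r)=[D^2h-H_h(r)]_r,\qquad \mathcal Tb=\av{b(\theta)\,(n\,\theta\otimes\theta-I)}.
\]

\begin{lemma}\label{mean}
For $0<r\leq1$ and $0<\tau\leq1/2$,
\begin{equation}\label{camp}
e_h(\tau r)\leq C\tau\,e_h(r)+C\tau^{-1/2}[\Delta h]_r .
\end{equation}
Moreover $H_h$ is locally absolutely continuous on $(0,1]$, and
\begin{equation}\label{drift}
rH_h'(r)=\mathcal T\big((\Delta h)(r\,\cdot)\big)\quad\text{for a.e. }r.
\end{equation}
\end{lemma}

\begin{proof}
Let $h_1$ be harmonic in $B_r$ and equal to $h$ on $\partial B_r$. Then $[D^2h-D^2h_1]_r\leq C[\Delta h]_r$ and $[D^2h_1-D^2h_1(0)]_{\tau r}\leq C\tau[D^2h_1-H_h(r)]_r$. As $D^2h_1(0)$ is trace-free, $e_h(\tau r)\leq2[D^2h-D^2h_1(0)]_{\tau r}$. This gives \eqref{camp}.

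Both sides of \eqref{drift} involve only the spherical harmonics of degree two of $h$. So let $h(r\theta)=\frac12\zeta(r)\,\theta\cdot K\theta$ with $K$ symmetric and trace-free. The divergence theorem gives $H_h=(\zeta'/r+n\zeta/r^2)K/(n+2)$, and both sides equal $(\zeta''+(n-1)\zeta'/r-2n\zeta/r^2)K/(n+2)$.
\end{proof}

\subsection{From growth to regularity}
In what follows $k$ is $\kappa$ or $\sigma$. In both cases $2<k\leq2+\frac23\e$, because $\mu_*\leq\frac12$ by Lemma \ref{ode} below. The rescaled map
\[
u_{x_0,r}(x)=r^{-k}\big(u(x_0+rx)-u(x_0)\big),\qquad u_r=u_{0,r},
\]
solves \eqref{EQ} with right-hand side $r^\gamma f(x_0+rx)$, where
\begin{equation}\label{gamma}
\gamma=p-k(p-1)=\e(k-1)-(k-2)\geq\e/3 .
\end{equation}
Call a solution $u\in W^{2,2n}(B_1)$ \emph{normalized} if $[D^2u]_1\leq1$, $|Du(0)|\leq1$ and $|f|\leq\e^2$. Our goal is to find $C_0$ such that every normalized solution satisfies
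\begin{equation}\label{G}
A(r):=r^{2-k}[D^2u]_r\leq C_0\qquad\text{whenever }0<r\leq1\text{ and }|Du(0)|\leq r^{k-1}.
\end{equation}

\begin{lemma}\label{reduce}
If \eqref{G} holds for all normalized solutions with values in $\R^N$, then (i) and (ii) of Theorem \ref{thm1} hold for these $k$ and $N$.
\end{lemma}

\begin{proof}
Constants here may also depend on $N,p,q,\beta,C_0$. In case (i), define $M$ with the $L^\infty$ norm of $f$. After dividing $u$ by $CM$, Lemma \ref{nondiv} lets us assume that $f$ has norm at most one and that $u_{x_0,1/4}$ is normalized for all $x_0\in B_{1/2}$. At a critical point, \eqref{G} and \eqref{morrey} give the decay in (i). Critical points outside $B_{1/2}$ are treated by rescaling.

Suppose $d=d(x_0):=|Du(x_0)|^{1/(k-1)}>0$. Then $d\leq1/4$, and $w=u_{x_0,d}$ satisfies $|Dw(0)|=1$ and $[D^2w]_1\leq C_0$. Thus $Dw$ is bounded in $C^{0,1/2}$, and $\frac12\leq|Dw|\leq2$ in a fixed ball $B_{2c}$. There each $\partial_iw$ solves a linear uniformly elliptic system in divergence form with $C^{0,1/2}$ coefficients, whose right-hand side is $\partial_i$ of the rescaled $f$. By the linear theory \cite[Chapters 5 and 7]{GM}, $D^2w$ is bounded in $L^q(B_c)$ in case (i), and in $C^{0,\beta}(B_c)$ in case (ii).

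In case (i), the mean of $|D^2u|^q$ over $B_{cd}(x_0)$ is therefore bounded. Vitali's covering lemma gives $D^2u\in L^q(B_{1/2})$, since $D^2u=0$ a.e. on the critical set.

In case (ii), $|D^2u(x_0)|\leq Cd^{k-2}$, and the $C^{0,\beta}$ seminorm of $D^2u$ on $B_{cd}(x_0)$ is at most $Cd^{k-2-\beta}\leq C$. Set $D^2u=0$ on the critical set. If $|x-x'|\geq c\max\{d(x),d(x')\}$, then $|D^2u(x)|+|D^2u(x')|\leq C|x-x'|^{k-2}$. Otherwise the seminorm bound applies. So the weak Hessian has a $C^{0,\beta}$ representative which obeys both estimates in (ii).
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write $y^a=\frac12x\cdot H^ax$, and put
\[
Q=\sum_a(H^a)^2,\quad\phi=|y|^2,\quad\psi=|Dy|^2=x\cdot Qx,\quad G=Dy^TDy,\quad\ell=\tfrac12\log\psi .
\]
Then $D\ell=Qx/\psi$ and $Gx=D\phi$. Since $y$ is harmonic, $\dv G=\psi D\ell$ and $\Delta\phi=2\psi$. On $\Sp$ the last identity reads
\begin{equation}\label{psiphi}
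\psi=2(n+2)\phi+\tfrac12\Delta_\Sp\phi .
\end{equation}
The field $W=GD\ell$ is homogeneous of degree one. Extended by zero to $\ker Q$ it is Lipschitz, because $|G|\leq\psi$ and $|DG|+|Qx|\leq C(y)\sqrt\psi$. With $\Sigma=\psi I-G$ we compute
\begin{equation}\label{divW}
\dv W=2\,\Sigma(D\ell,D\ell)+\frac{G:Q-|Qx|^2}{\psi}.
\end{equation}

We claim that the last term has nonnegative mean. Take $Q=\operatorname{diag}(q_i)$ and let $h_{im}=\sum_a(H^a_{im})^2$, so that $q_i=\sum_mh_{im}$. Only indices with $q_i>0$ occur below. For them,
\[
b_i:=\E\frac{x_i^2}{\psi}=\frac12\int_0^\infty\frac1{1+\tau q_i}\prod_m(1+\tau q_m)^{-1/2}\,d\tau ,
\]
so $q_i\leq q_m$ implies $b_i\geq b_m$. By parity, the mean in question equals
\[
\sum_{i,m}h_{im}(q_m-q_i)b_i=\sum_{i<m}h_{im}(q_m-q_i)(b_i-b_m)\geq0 .
\]

On $\Sp$ we have $D\ell=\theta+\nabla\ell$ and $G\theta=4\phi\,\theta+\nabla\phi$. Let $J=\av{\nabla\phi\cdot\nabla\ell}$. The divergence theorem and \eqref{psiphi} give
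\[
\av{\dv W}=n\av{W\cdot\theta}=4n\av\phi+nJ,\qquad
\av{\Sigma(D\ell,D\ell)}=2n\av\phi-2J+\av{\Sigma(\nabla\ell,\nabla\ell)}.
\]
Hence \eqref{divW} yields $(n+4)J\geq2\av{\Sigma(\nabla\ell,\nabla\ell)}$. Finally, $G\geq0$ has trace $\psi$ and $G(\theta,\theta)=4\phi$. So $\Sigma(\xi,\xi)\geq4\phi|\xi|^2$ for $\xi\perp\theta$, which completes the proof. \qed

\section{Proof of Theorem \ref{thm1}}\label{pf1}

In this section $k=\kappa$. Let $u\in W^{2,2n}(B_1)$ be a solution. With $r=e^t$, define on $(-\infty,0)\times\Sp$
\[
v=r^{-k}u(r\theta),\qquad X=r^{1-k}Du(r\theta),\qquad Z=r^{2-k}D^2u(r\theta),\qquad g=-r^{2-k}(|Du|^\e f)(r\theta),
\]
and
\begin{equation}\label{Lam}
\Lambda=X\cdot Z-(k-1)|X|^2\theta=\tfrac12\partial_t|X|^2\,\theta+\tfrac12\nabla|X|^2,\qquad F=\cN(X)[Z]-(k-1)X\theta .
\end{equation}
Thus $F=X\Lambda/|X|^2$ where $X\neq0$. Since $X\theta=v_t+kv$, equations \eqref{ND} and \eqref{kappa} become
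\begin{equation}\label{cyl}
\mathcal Pv:=v_{tt}+\nu v_t+\Delta_\Sp v+2nv=\e F+g,\qquad\nu=2k+n-2-\e(k-1).
\end{equation}
Let $y(t)\in\mathcal H$ be the $L^2(\Sp)$ projection of $v(t,\cdot)$. We measure the rest of $v$ by
\[
\rho(t)^2=\|v-y\|_{H^2(\Sp)}^2+\|v_t\|_{H^1(\Sp)}^2+\|v_{tt}\|^2 .
\]
With $\phi=|y|^2$ and $\psi=|Dy|^2$ as before, put
\[
\cD(t)=\frac{\|\nabla\psi\|^2+\e\|\nabla\phi\|^2}{\|y\|^2},\qquad\cD=0\ \text{ if }y=0 .
\]
Since $\phi$ and $\psi$ are scalar polynomials of degree at most four, all their norms on $\Sp$ are comparable independently of $N$. In particular $\cD\leq C\|y\|^2$.

\subsection{An estimate on each sphere}
The next lemma does not use the equation.

\begin{lemma}\label{slice}
Let $c_0=k/(k^2+2n)$. For a.e. $t$,
\[
\|F\|^2\leq C(\rho^2+\cD),\qquad\e\av{F\cdot y-c_0\,\Lambda\cdot\theta}\geq c\,\e\cD-C\rho^2 .
\]
\end{lemma}

\begin{proof}
Fix $t$. Let $X_y,Z_y,\Lambda_y,F_y$ be the quantities above for the homogeneous map $|x|^{k-2}y(x)$. Then $d:=|X-X_y|+|Z-Z_y|$ satisfies $\|d\|\leq C\rho$. The case $y=0$ is immediate, so by homogeneity we assume $\|y\|=1$.

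Put $a=\|\nabla\psi\|$ and $b=\|\nabla\phi\|$, so that $\cD=a^2+\e b^2$. By \eqref{psiphi} we have $a\leq Cb$, and there is $a_0=a_0(n)>0$ such that $\psi\geq1$ on $\Sp$ if $a\leq a_0$. The number $\vartheta=k^2-4$ is comparable to $\e$, and
\[
|X_y|^2=\psi+\vartheta\phi,\qquad\Lambda_y=\tfrac12\nabla(\psi+\vartheta\phi),\qquad X_y^Ty=k\phi\,\theta+\tfrac12\nabla\phi .
\]

\emph{Step 1: the main term.} Since $4\phi\leq\psi$,
\[
4\av{F_y\cdot y}=\av{\frac{\nabla\phi\cdot\nabla\psi+\vartheta|\nabla\phi|^2}{\psi+\vartheta\phi}}
\geq\av{\frac{\nabla\phi\cdot\nabla\psi}{\psi}}+\frac\vartheta2\av{\frac{|\nabla\phi|^2-|\nabla\psi|^2}{\psi+\vartheta\phi}}.
\]
By Proposition \ref{key} and $\psi\leq C$, the first term on the right is at least $c\av{\phi|\nabla\psi|^2}$. A product of two nonzero polynomial functions on $\Sp$ is nonzero. Compactness in finite dimensions, applied to each component of $y$, therefore gives $\av{\phi|\nabla\psi|^2}\geq ca^2$.

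Also $\av{|\nabla\psi|^2/\psi}\leq Ca^2$. This is clear if $a\leq a_0$, and otherwise it follows from $|\nabla\psi|^2\leq C\psi$. Hence, for small $\e$,
\begin{equation}\label{main}
\av{F_y\cdot y}\geq c\,\cD .
\end{equation}

\emph{Step 2: the case $a\leq a_0$.} Here $|X_y|\geq1$. Where $X\neq0$ we have the factorization
\[
F\cdot y-c_0\Lambda\cdot\theta=\Lambda\cdot\Gamma,\qquad\Gamma=\frac{X^Ty}{|X|^2}-c_0\theta .
\]
Define $\Gamma_y$ likewise, so that $\Lambda_y\cdot\Gamma_y=F_y\cdot y$. As $\av\phi=1$ and $\av{|X_y|^2}=k^2+2n$, the choice of $c_0$ gives $|\Gamma_y|\leq Cb$. Moreover $|\Lambda_y|\leq C(a+\e b)\leq Cb$.

At points where $|X-X_y|\leq\frac12$ we have $|\Lambda-\Lambda_y|+|\Gamma-\Gamma_y|\leq Cd$, and so
\[
|F|\leq C(d+a+\e b),\qquad|F\cdot y-c_0\Lambda\cdot\theta-F_y\cdot y|\leq Cd(b+d).
\]
At the other points $d\geq\frac12$, so $|F|\leq Cd$ and $|\Lambda|\leq Cd^2$, and the same bounds hold. We integrate them, and use \eqref{main} together with $\e b\rho\leq\eta\e^2b^2+\rho^2/\eta$ for a small $\eta=\eta(n)$. Both claims follow.

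\emph{Step 3: the case $a>a_0$.} Now $\cD\geq a_0^2$, and the first claim follows from $|F|\leq C(1+d)$. In suitable coordinates $|X_y|\geq\sqrt\psi\geq c|\theta_1|$, so $|X_y|^{-1/2}$ is bounded in $L^{4/3}(\Sp)$. By \eqref{Nlip} and H\"older's inequality,
\[
\av{|F-F_y|}\leq C\av{d+d^{1/2}|X_y|^{-1/2}}\leq C(\rho+\rho^{1/2}).
\]
Also $|\Lambda\cdot\theta|=|(\Lambda-\Lambda_y)\cdot\theta|\leq C(d+d^2)$. By \eqref{main} and Young's inequality,
\[
\av{F\cdot y-c_0\Lambda\cdot\theta}\geq c\cD-C(\rho^{1/2}+\rho^2)\geq\tfrac c2\cD-C'\rho^2 .\qedhere
\]
\end{proof}

\subsection{The Lyapunov functional}
The constant in the next proposition is independent of the length of the interval. This is what produces the exact exponent.

\begin{proposition}\label{lyap}
Let $t_1\leq-1$, and put $I=[t_1,-1]$, $I_-=[t_1-1,t_1]$, $I_+=[-1,0]$ and $I^*=I_-\cup I\cup I_+$. Then
\[
\int_{I_-}\|y\|^2+\int_I(\e\cD+\rho^2)\leq C\mathcal B,
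\]
where
\[
\mathcal B=\int_{I_+}\|y\|^2+\int_{I_-\cup I_+}\rho^2+\int_{I^*}\|g\|\,(\|g\|+\|y\|).
\]
\end{proposition}

\begin{proof}
On spherical harmonics of degree $m$, the Fourier symbol of $\mathcal P$ in $t$ is $-\xi^2+i\nu\xi+2n-m(m+n-2)$. For $m\neq2$ its modulus is at least $c(1+\xi^2+m^2)$. The component $m=2$ of $\mathcal Pv$ is $(\partial_t+\nu)y'$, and $|i\xi+\nu|\geq c(1+|\xi|)$.

Let $\chi$ be a smooth cutoff, equal to one on $I$ and supported in $I^*$. Plancherel's theorem, applied to $\chi(v-y)$ and $\chi y'$, gives
\[
\int_I\rho^2\leq C\int_{I^*}\|\mathcal Pv\|^2+C\int_{I_-\cup I_+}\rho^2 .
\]
We insert \eqref{cyl} and the first bound of Lemma \ref{slice}, and absorb the term $C\e^2\rho^2$. This yields
\begin{equation}\label{rho}
\int_{I^*}\rho^2\leq C\e^2\Big(\int_I\cD+\int_{I_-}\|y\|^2\Big)+C\mathcal B .
\end{equation}

Next consider the absolutely continuous function
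\[
\mathcal E(t)=\frac\nu2\|y\|^2+\av{y\cdot y'}-\frac{\e c_0}2\|X\|^2 .
\]
It satisfies $c\|y\|^2-C\rho^2\leq\mathcal E\leq C(\|y\|^2+\rho^2)$. By \eqref{Lam}, \eqref{cyl} and Lemma \ref{slice},
\[
\mathcal E'=\|y'\|^2+\e\av{F\cdot y-c_0\Lambda\cdot\theta}+\av{g\cdot y}\geq c\,\e\cD-C\rho^2-\|g\|\,\|y\| .
\]
Integrate this against the piecewise linear function which equals one on $I$ and vanishes at the ends of $I^*$. The left side gives $\int_{I_+}\mathcal E-\int_{I_-}\mathcal E$, and hence
\[
\int_{I_-}\|y\|^2+\e\int_I\cD\leq C\int_{I^*}\rho^2+C\mathcal B .
\]
For small $\e$, this and \eqref{rho} prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{reduce}, (i) and (ii) follow from \eqref{G}. Let $u$ be normalized, with $u(0)=0$. Fix $r_*\in(0,1]$ with $|Du(0)|\leq r_*^{k-1}$, and let $S=\max\{1,\sup_{[r_*,1]}A\}$. We must bound $S$.

For $r\in[r_*,1]$, \eqref{morrey} gives $|Du|\leq CSr^{k-1}$ in $B_r$. Together with \eqref{ND} and \eqref{gamma}, this shows that
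\begin{equation}\label{small}
r^{2-k}[\Delta u]_r\leq C\e S,\qquad\|y(t)\|\leq CS,\qquad\|g(t)\|\leq C\e^2Se^{\gamma t}
\end{equation}
for such $r$ and for $\log r_*-1\leq t\leq0$.

Let $\tau\leq1/e$ be chosen later, and suppose $r_*\leq r\leq\tau$. By \eqref{camp} at radius $r/\tau$ and $k\leq5/2$,
\[
r^{2-k}e_u(r)\leq C\eta S,\qquad\eta:=\tau^{1/2}+\e/\tau .
\]
Write $u=Du(0)x+P+h$, where $P\in\mathcal H$ has Hessian $H_u(r)$. Then $h(0)=0$, $Dh(0)=0$ and $[D^2h]_r=e_u(r)$.

Take $t_1=\log r$ in Proposition \ref{lyap}. On $I_-\times\Sp$, the contributions of $Du(0)x$ and $h$ to $v$ have $H^2$ norms at most $C$ and $C\eta S$ respectively. The contribution of $P$ is $e^{(2-k)t}P(\theta)$. It lies in $\mathcal H$, and its $t$-derivatives carry a factor $k-2\leq\eta$. Therefore
\[
\int_{I_-}\rho^2\leq C(1+\eta S)^2,\qquad A(r)\leq C\Big(\int_{I_-}\|y\|^2\Big)^{1/2}+C\eta S .
\]
In $\mathcal B$, the integrals over $I_+$ are at most $C$ by the normalization. The term containing $g$ is at most $C\e^2S^2/\gamma\leq C\e S^2$ by \eqref{small}. Proposition \ref{lyap} now gives
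\[
A(r)\leq C+C(\eta+\sqrt\e)\,S .
\]
Choose first $\tau$ and then $\delta$, depending only on $n$, so that the coefficient of $S$ is at most $\frac12$. For $r\geq\tau$ we have $A(r)\leq1/\tau$ directly. Hence $S\leq C$, which is \eqref{G}.

For (iii), let $u$ be $p$-harmonic and homogeneous of degree $k$. Then $v$ is independent of $t$ and $g=0$. Letting $t_1\to-\infty$ in Proposition \ref{lyap} gives $\rho=\cD=0$. That is, $v=y$ and $|y|$ is constant on $\Sp$. Conversely, for such $y$ the function $\psi$ is constant on $\Sp$ by \eqref{psiphi}. So $F=0$ and \eqref{cyl} holds with $g=0$. The map $|x|^{k-2}y$ is then $p$-harmonic away from the origin, and also across it, being $C^1$.
\end{proof}

\section{The scalar equation}\label{scalar}

From now on $N=1$.

\subsection{The limiting differential equation}
For a trace-free symmetric matrix $H$ put
\[
a_H(x)=\cN(Hx)[H]=\frac{x\cdot H^3x}{|Hx|^2},\qquad\cV(H)=\mathcal Ta_H=\E\big[a_H\,(x\otimes x-I)\big],
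\]
with $a_0=0$. The field $\cV$ is continuous, odd, homogeneous of degree one, and equivariant under conjugation by $O(n)$. It is smooth near invertible matrices. We say that $H\neq0$ has type $(j',l')$ if it has $j'$ positive and $l'$ negative eigenvalues. Define $\mu_{j',l'}$ by the integral in \eqref{sigma}, and let $\mathcal O=\{\pm R^TH_*R:R\in O(n)\}$.

\begin{lemma}\label{ode}
We have $\cV(H_*)=\mu_*H_*$ with $0<\mu_*\leq\frac12$. Moreover:
\begin{itemize}
\item[(a)] If $H'=-\cV(H)$ on $(0,\infty)$, then as $s\to\infty$ either $e^{\mu_*s}|H(s)|\to0$ or $\operatorname{dist}(H(s)/|H(s)|,\mathcal O)\to0$.
\item[(b)] If $K'=-D\cV(H_*)K$ and $|K(0)|\leq1$, then $|e^{\mu_*s}K(s)-K_0|\leq e^{-cs}$ for some $K_0=bH_*+H_*\Omega-\Omega H_*$, with $\Omega$ antisymmetric and $|b|+|\Omega|\leq C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H=\operatorname{diag}(\lambda_i)\neq0$. Then $\cV(H)$ is diagonal, with entries
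\[
\E[x_i\partial_ia_H]=2\sum_m\lambda_i^2\lambda_m^2(\lambda_i-\lambda_m)\,\E\frac{x_i^2x_m^2}{|Hx|^4}.
\]
Put
\[
\Phi=\prod_m(1+\tau\lambda_m^2)^{-1/2},\qquad w_m=\frac{\tau\lambda_m^2}{1+\tau\lambda_m^2},\qquad w=\sum_mw_m,\qquad\bar\lambda=\frac1w\sum_mw_m\lambda_m .
\]
Using $z^{-2}=\frac14\int_0^\infty\tau e^{-\tau z/2}d\tau$, the entries become $\lambda_i\mathcal R(\lambda_i)$, where
\begin{equation}\label{rate}
\mathcal R(\lambda)=\frac12\int_0^\infty\frac{\lambda(\lambda-\bar\lambda)}{1+\tau\lambda^2}\,w\,\Phi\,d\tau .
\end{equation}
If $|H|=1$, two eigenvalues have modulus at least $c$, so $\Phi\leq C/(1+\tau)$. Since $|\lambda|/(1+\tau\lambda^2)\leq\tau^{-1/2}$, we get $|\mathcal R(\lambda_i)|\leq C$. By scaling this bound holds for all $H\neq0$.

\emph{Step 1: two-valued spectra.} Suppose the nonzero eigenvalues are $\sqrt{l'/j'}$, with multiplicity $j'$, and $-\sqrt{j'/l'}$, with multiplicity $l'$. Then
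\[
-\Phi'=\frac{(j'+l')(1+\tau)\,\Phi}{2(1+\tau l'/j')(1+\tau j'/l')} .
\]
For both eigenvalues \eqref{rate} equals $-\int_0^\infty\frac\tau{1+\tau}\Phi'\,d\tau=\mu_{j',l'}$. So $\cV(H)=\mu_{j',l'}H$.

For $\tau>0$, the function $j'\log(1+\tau l'/j')+l'\log(1+\tau j'/l')$ is symmetric and strictly increasing in each variable. It is strictly concave on the segment $j'+l'=n$, each term being the perspective of a strictly concave function. Hence, among pairs with $j'+l'\leq n$, the number $\mu_{j',l'}$ is smallest exactly when $\{j',l'\}=\{j,l\}$. In particular $\mu_*\leq\mu_{1,1}=\frac12$.

\emph{Step 2: pinching.} Let $\lambda$ and $\lambda'$ be the largest and the smallest positive eigenvalue of a general $H\neq0$. We have
\[
\frac{\lambda(\lambda-\bar\lambda)}{1+\tau\lambda^2}-\frac{\lambda'(\lambda'-\bar\lambda)}{1+\tau\lambda'^2}
=\frac{(\lambda-\lambda')\,\{\lambda+\lambda'-\bar\lambda+\tau\lambda\lambda'\bar\lambda\}}{(1+\tau\lambda^2)(1+\tau\lambda'^2)} .
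\]
The expression in braces is at least $\lambda'$. If $\bar\lambda\geq0$, this follows from $\bar\lambda\leq\lambda$. If $\bar\lambda<0$, it follows from the trace condition, which gives
\[
w\bar\lambda=-\sum_m\frac{\lambda_m}{1+\tau\lambda_m^2}\geq-\sum_{\lambda_m>0}\frac{w_m}{\tau\lambda_m}\geq-\frac w{\tau\lambda'} .
\]
Since $\lambda$ is comparable to $|H|$, we conclude that
\begin{equation}\label{pinch}
\mathcal R(\lambda)-\mathcal R(\lambda')\geq c(n,L)\,(\lambda/\lambda'-1)\qquad\text{if }\lambda/\lambda'\leq L .
\end{equation}

\emph{Step 3: proof of (a).} The matrix $\cV(H)$ acts as a scalar on each eigenspace of $H$. So the ordered eigenvalues of a solution satisfy $\frac{d}{ds}\lambda_i=-\lambda_i\mathcal R(\lambda_i)$. Since $\mathcal R$ is bounded, either $H\equiv0$ or $H$ has a constant type $(j',l')$.

In the second case \eqref{pinch} shows that $\lambda/\lambda'$ decreases to $1$. The same holds for the negative eigenvalues, because $\cV$ is odd. Thus the spectrum of $H/|H|$ tends to a multiple of the one in Step 1, and $(\log|H|)'\to-\mu_{j',l'}$. If $\{j',l'\}=\{j,l\}$ we get the second alternative. Otherwise $\mu_{j',l'}>\mu_*$, and we get the first.

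\emph{Step 4: proof of (b).} The trace-free symmetric matrices split orthogonally into $\R H_*$, the off-diagonal block, and the two trace-free diagonal blocks. The first two summands consist of the matrices $bH_*+H_*\Omega-\Omega H_*$. On them $D\cV(H_*)$ is multiplication by $\mu_*$, by homogeneity and equivariance.

The nonzero summands are pairwise inequivalent, absolutely irreducible representations of $O(j)\times O(l)$. So $D\cV(H_*)$ acts as a scalar on each trace-free diagonal block. Linearizing \eqref{pinch} at $\pm H_*$ shows that these scalars exceed $\mu_*$. This proves (b), with $K_0$ the projection of $K(0)$ onto the first two summands.
\end{proof}

\begin{lemma}\label{exist}
For small $\e$ there is an $O(j)\times O(l)$-invariant $p$-harmonic function $U=|x|^\sigma\varphi(x/|x|)$ on $\R^n$ such that \eqref{sigma} holds and $\varphi\to P_*$ in $C^3(\Sp)$ as $\e\to0$.
\end{lemma}

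\begin{proof}
Consider invariant $\varphi\in C^{3,1/2}(\Sp)$ with $\varphi-P_*$ orthogonal to $P_*$. Since $DP_*\neq0$ on $\Sp$, the map
\[
(\e,\sigma,\varphi)\longmapsto\big(\Delta U-\e\,\cN(DU)[D^2U]\big)\big|_\Sp
\]
into invariant $C^{1,1/2}$ functions is smooth near $(0,2,P_*)$, where it vanishes. Its derivative in $(\sigma,\varphi)$ is $(n+2)\dot\sigma P_*+(\Delta_\Sp+2n)\dot\varphi$. This is an isomorphism, because $P_*$ spans the invariant elements of $\mathcal H$.

The implicit function theorem gives a locally unique branch $(\sigma,\varphi)$. Differentiating at $\e=0$ and applying $\mathcal T$ gives $\dot\sigma H_*=\cV(H_*)$, which is \eqref{sigma}. As $U$ is $C^1$, it is a solution across the origin.
\end{proof}

For the rest of the paper $k=\sigma$. Note that $|DU|\geq c|x|^{k-1}$ and $|D^2U|\leq C|x|^{k-2}$.

\subsection{The slow variable}
Put $r(s)=e^{-s/\e}$, and write $r_i(s)$ when $\e=\e_i$. Then $r(s)^{2-k}\leq e^s$, and $r(s)^{2-k}\to e^{\mu_*s}$ as $\e\to0$. By \eqref{gamma}, $r(s)^\gamma\leq\frac12$ for $s\geq3$.

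\begin{lemma}\label{slow}
Fix $L\geq1$, and consider functions $h\in W^{2,2n}(B_1)$ with
\begin{equation}\label{class}
[D^2h]_1\leq1,\qquad[\Delta h]_r\leq L\e\,(1+[D^2h]_r)\quad\text{for }0<r\leq1 .
\end{equation}
\begin{itemize}
\item[(a)] $[D^2h]_{r(s)}\leq Ce^{Cs}$ for $s\geq0$, with $C=C(n,L)$.
\item[(b)] Let $h_i$ satisfy \eqref{class} with $\e_i\to0$. Along a subsequence there is a continuous path $H(s)$, $s\geq0$, of trace-free symmetric matrices such that $|H(0)|\leq1$ and
\[
[D^2h_i-H(s)]_{r_i(s_i)}\to0\quad\text{whenever }s_i\to s>0 .
\]
\item[(c)] Suppose in addition that $\e_i^{-1}(\Delta h_i)(r_i(s_i)\,\cdot)\to b_s$ in $L^1(B_1\setminus B_{1/2})$ whenever $s_i\to s>0$, with $b_s$ homogeneous of degree zero. Then $H'(s)=-\mathcal Tb_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\tau$ so that the first coefficient in \eqref{camp} is at most $\frac12$. Let $e_m=e_h(\tau^m)$ and $Y_m=1+|H_h(\tau^m)|+e_m$. Lemma \ref{mean} gives
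\[
e_{m+1}\leq\tfrac12e_m+C\e Y_m,\qquad|H_h(r)-H_h(\tau^m)|\leq C\e Y_m\quad\text{for }\tau^{m+1}\leq r\leq\tau^m .
\]
Hence $Y_{m+1}\leq(1+C\e)Y_m$, which proves (a). It also follows that $e_h(r(s))\leq Ce^{-cs/\e}+C\e e^{Cs}$, and that
\[
|H_h(r(s))-H_h(r(s'))|\leq Ce^{Cs}(s-s'+\e)\quad\text{for }0\leq s'\leq s .
\]
The Arzel\`a--Ascoli argument gives (b), with $H_{h_i}(r_i(s))\to H(s)$ locally uniformly.

In (c), the hypothesis implies that $b_s$ is continuous in $s$ and that the convergence is locally uniform for $s>0$. By \eqref{drift}, halving the radius $r_i(s)$ changes $H_{h_i}$ by $-\e_i\log2\,(\mathcal Tb_s+o(1))$, while $s$ increases by $\e_i\log2$. Summing these increments proves (c).
\end{proof}

\subsection{Stability of the homogeneous solution}
Write $U_{a,R}(x)=aU(Rx)$. We follow the classical iteration for integrable cones \cite{AA}. Here each step spans about $1/\e$ dyadic scales, and all thresholds are independent of $\e$.

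\begin{lemma}\label{step}
There are $T_1\geq3$, $C_1$ and $\omega_0>0$, depending only on $n$, with the following property for small $\e$. Let $u\in W^{2,2n}(B_1)$ solve \eqref{EQ}, let $\frac12\leq a\leq2$ and $0<\omega\leq\omega_0$, and assume
\[
Du(0)=0,\qquad[D^2(u-U_{a,R})]_1\leq\omega,\qquad|f|\leq\e^{3/2}\omega .
\]
Then $[D^2(u_r-U_{a,R})]_1\leq C_1\omega$ for $r(T_1)\leq r\leq1$. Moreover there are $a',R'$ with
\[
|a'-a|+|R'-R|\leq C_1\omega,\qquad[D^2(u_{r(T_1)}-U_{a',R'})]_1\leq\omega/2 .
\]
\end{lemma}

\begin{proof}
We may assume $R=I$. Fix $T_1\geq3$ so that $e^{-cT_1}\leq\frac14$ in Lemma \ref{ode}(b). Let $V=aU$ and $h=(u-V)/\omega$. Then
\begin{equation}\label{diff}
\frac{\Delta h}\e=\cN(Du)[D^2h]+\frac{\cN(DV+\omega Dh)-\cN(DV)}\omega[D^2V]+O(\e^{1/2}).
\end{equation}
By \eqref{Nlip}, $|\Delta h|\leq C\e(|D^2h|+|Dh|/|x|+1)$. Since $Dh(0)=0$, \eqref{morrey} shows that $h$ satisfies \eqref{class} with $L=L(n)$. Lemma \ref{slow}(a) gives the first claim.

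Suppose the second claim fails, for a large fixed $C_1$, along a sequence with $\e_i\to0$, $\omega_i\to0$ and $a_i\to a$. Let $K(s)$ be the path given by Lemma \ref{slow}(b) for $h_i$. Let $s_i\to s>0$ and $r=r_i(s_i)$. Then $r^{-2}V_i(r\,\cdot)\to ae^{-\mu_*s}P_*$ in $C^2$ on $\overline B_1\setminus B_{1/2}$, and $r^{-1}Dh_i(rx)\to K(s)x$ uniformly. So the rescaled right side of \eqref{diff} tends to $\frac d{dz}a_{H_*+zK(s)}\big|_{z=0}$ in $L^1$ of that annulus. By Lemma \ref{slow}(c), $K'=-D\cV(H_*)K$.

Take $K_0,b,\Omega$ from Lemma \ref{ode}(b), and put $a_i'=a_i+\omega_ib$ and $R_i'=\exp(\omega_i\Omega/a)$. The functions $(U_{a_i',R_i'}-V_i)/\omega_i$ are homogeneous of degree $k$. By Lemma \ref{exist}, their Hessians tend to $K_0$ in $L^{2n}(B_1)$. Therefore
\[
\omega_i^{-1}\big[D^2\big((u_i)_{r_i(T_1)}-U_{a_i',R_i'}\big)\big]_1\longrightarrow|e^{\mu_*T_1}K(T_1)-K_0|\leq\tfrac14 ,
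\]
which is a contradiction.
\end{proof}

\begin{proposition}\label{stable}
There is $\eta=\eta(n)>0$ with the following property for small $\e$. Let $u\in W^{2,2n}(B_1)$ solve \eqref{EQ} with
\begin{equation}\label{near}
[D^2u-H_*]_1+|Du(0)|\leq\eta,\qquad|f|\leq\e^2 .
\end{equation}
Then $u$ has a critical point $x_1\in B_{1/4}$ such that
\[
[D^2u_{x_1,r}]_1\leq C\quad\text{for }0<r\leq\tfrac12,\qquad|Du(x)|\geq c|x-x_1|^{k-1}\quad\text{in }B_{1/2}(x_1).
\]
Moreover $u_{x_1,r}\to U_{a,R}$ in $C^1(\overline B_1)$ as $r\to0$, for some $a\in[\frac12,2]$ and $R\in O(n)$.
\end{proposition}

\begin{proof}
By \eqref{morrey}, the map $x\mapsto x-H_*^{-1}Du(x)$ sends $\overline B_{1/4}$ into $B_{C\eta}$. Brouwer's theorem gives a critical point $x_1$. Fix a small $\omega=\omega(n)\leq\omega_0$. If $\eta$ and $\e$ are small, $u_{x_1,1/2}$ satisfies the hypotheses of Lemma \ref{step} with $a=1$ and $R=I$.

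Rescaling by $r(T_1)$ reduces the bound on $f$ by at least one half. So we may apply the lemma repeatedly, with $2^{-m}\omega$ at step $m$. The parameters $(a_m,R_m)$ move by at most $2C_1\omega\leq\frac12$ in total, and they converge. For $r(T_1)^{m+1}\leq2r\leq r(T_1)^m$ we obtain
\[
[D^2(u_{x_1,r}-U_{a_m,R_m})]_1\leq C_12^{-m}\omega .
\]
All the claims follow from this, \eqref{morrey} and $|DU|\geq c$ on $\Sp$, provided $\omega$ was chosen small enough.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{pf2}

Within a bounded interval of the slow variable, a solution either loses half of its size or comes close to the stable singularity. We use the notation $A(r)=[D^2u_r]_1$ from \eqref{G}.

\begin{lemma}\label{dich}
There is $T=T(n)\geq3$ with the following property for small $\e$. If $u$ is normalized and $|Du(0)|\leq r(T)^{k-1}$, then for some $r\in[r(T),r(3)]$ one of the following holds:
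\begin{itemize}
\item[(A)] $A(r)\leq\frac12$;
\item[(B)] $A(r)>\frac12$, and $u_r/A(r)$ satisfies \eqref{near} up to a change of sign and an orthogonal change of variables.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_i$ with $T_i\to\infty$ and $\e_i\to0$. By \eqref{ND}, normalized solutions satisfy \eqref{class} with $L=L(n)$. Let $H$ be the path from Lemma \ref{slow}(b).

If $s_i\to s>0$ and $r=r_i(s_i)$, then $Du_i(0)/r\to0$. So $r^{-1}Du_i(rx)\to H(s)x$ uniformly in $B_1$. By \eqref{ND} and dominated convergence, Lemma \ref{slow}(c) applies with $b_s=a_{H(s)}$. Thus $H'=-\cV(H)$. Moreover, for each fixed $s>0$ the Hessian of $(u_i)_{r_i(s)}$ tends to $e^{\mu_*s}H(s)$ in $L^{2n}(B_1)$, and its gradient at the origin tends to zero.

In the first case of Lemma \ref{ode}(a), alternative (A) holds at a fixed large $s$ for all large $i$. In the second case, fix $s\geq3$ with $\operatorname{dist}(H(s)/|H(s)|,\mathcal O)<\eta$. For large $i$, if (A) fails at $r=r_i(s)$, then (B) holds there. Indeed the right-hand side for $u_r/A(r)$ is bounded by $2r^\gamma\e^2\leq\e^2$. In both cases we have a contradiction.
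\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{slow}(a), every normalized solution satisfies
\begin{equation}\label{crude}
A(r)\leq C\qquad\text{for }r(T)\leq r\leq1 .
\end{equation}
We prove \eqref{G}. Let $u$ be normalized, $0<r_*\leq1$ and $|Du(0)|\leq r_*^{k-1}$. If $r_*\geq r(T)$ we use \eqref{crude}. Otherwise Lemma \ref{dich} provides a radius $r>r_*$, and we set $r'=r_*/r$.

In case (A), $u_r$ is normalized and $|Du_r(0)|\leq(r')^{k-1}$. We replace $(u,r_*)$ by $(u_r,r')$, which does not change the quantity to be bounded. Since $r\leq r(3)<1$, this can happen only finitely many times.

In case (B), apply Proposition \ref{stable} to $w=u_r/A(r)$. As $|Dw(0)|\leq2(r')^{k-1}$, its critical point satisfies $|x_1|\leq Cr'$. If $r'+|x_1|\leq\frac12$, the inclusion $B_{r'}\subset B_{r'+|x_1|}(x_1)$ gives $[D^2w]_{r'}\leq C(r')^{k-2}$. If not, then $r'\geq c$ and the same bound follows from $[D^2w]_1=1$. Hence $A(r_*)\leq CA(r)\leq C$ by \eqref{crude}. This proves \eqref{G}, and Lemma \ref{reduce} gives (i) and (ii) with $k=\sigma$.

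Finally let $Du(x_0)=0$. After translating and rescaling, we may assume that $x_0=0$ and that $u$ is normalized. Apply Lemma \ref{dich}. In case (A), the function $2u_r$ is again normalized, because $2r^\gamma\leq1$, and we apply the lemma to it. If (A) occurs at every step, then \eqref{crude} gives $A(r)\to0$ as $r\to0$, and the expansion holds with $a=0$. If (B) occurs at some step, the gradient bound in Proposition \ref{stable} forces $x_1=0$. That proposition then gives the expansion with $a\neq0$.
\end{proof}

\end{document}
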